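\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\Attack}{\textnormal{\scshape Attack}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\Patrascu}{P\v{a}tra\c{s}cu}

\title{Randomness Is Needed to Solve the Dictionary Problem\\(In Constant Time)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a cell-probe lower bound for deterministic dictionaries. A
deterministic structure that stores $n$ keys of $2\lg n$ bits in
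$n\lg^{O(1)}n$ words of $O(\lg n)$ bits, and inserts in polylogarithmic time,
needs $\Omega(\lg\lg n)$ time per membership query. This holds with
amortization and without deletions. For keys and words of $\lg^{1+\eps}n$
bits, it holds with any polynomial amount of space. In both settings, constant
query time forces insertion time $n^{\Omega(1)}$.

Randomized hash tables take constant time, so this separates deterministic from
randomized dictionaries. It also determines exactly which word sizes, universes
and space bounds allow deterministic constant time. In external memory the
bound is $\Omega(\lg\log_B n)$, even with a cache of $n^{1-\eps}$ bits.
\end{abstract}

\section{Introduction}

\paragraph{The case for determinism.}
A dictionary stores a changing set of at most $n$ keys from a universe $[u]$
and reports whether a given key is present. With randomization, the problem is
well understood. Dynamic perfect hashing~\cite{dkm} uses linear space, answers
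queries in constant time, and performs updates in constant expected amortized
time. In external memory, with pages of $B$ words, an update can cost far less
than one access. Iacono and \Patrascu~\cite{ip} used hashing to obtain update
time $O(\lambda/B)$ and query time $O(\log_\lambda n)$ for a wide range of
$\lambda$, and proved this trade-off optimal; see also~\cite{cfs}. Their lower
bound, like that of Verbin and Zhang~\cite{vz}, has to stop at update time $1$,
where ordinary hash tables take over.

All of these upper bounds draw a hash function at random and assume that the
keys do not depend on it. For a static set the random draw can be
avoided~\cite{fks,hmp}. Whether it can be avoided for a changing set is one of
the basic questions about data structures: \emph{is there a deterministic
dictionary with constant time per operation?} This is the first problem on the
list that Thorup compiled in memory of \Patrascu~\cite{thorup}.

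Deterministic structures come fairly close. In linear space, exponential search
trees~\cite{at} take time $O(\lg\lg n\cdot\lg\lg u/\lg\lg\lg u)$ per operation.
For every word size, one can combine query time $(\lg\lg n)^{O(1)}$ with
polylogarithmic update time~\cite{pagh}, or constant query time with update
time $O(n^\eps)$~\cite{hmp}.

\paragraph{The restricted-model barrier.}
Superconstant lower bounds have been proved for several classes of multilevel
hashing schemes, by Dietzfelbinger et al.~\cite{dkm}, by Mehlhorn, N\"aher and
Rauch~\cite{mnr}, and by Sundar~\cite{sundar91}. In these models the hash
functions are explicit parts of the structure, and the model fixes the cost of
replacing one. An adversary can therefore look at the current function and
insert keys that collide under it.

A general data structure offers no such target. It may store each key under many
hash functions at once, as expander-based dictionaries do~\cite{berger}, and
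redirect all queries to another function by changing one word. It may also
change the function for only a part of the universe.

For the unrestricted cell-probe model, the closest earlier work is an
unpublished manuscript of Sundar~\cite{sundar93}. It is reported
(see~\cite{pagh,hmp}) to state an amortized bound of
$\Omega(\lg\lg n/\lg\lg\lg n)$ per operation for polylogarithmic word size. We
have not seen that manuscript. We know of no published proof of a superconstant
bound, and the question is listed as open in~\cite{thorup}. We prove the
following trade-off, which gives a larger bound.

\begin{theorem}\label{thm:main}
Consider a deterministic data structure that supports membership queries and up
to $n$ insertions from $[u]$, in the cell-probe model with $S$ cells of $w$ bits
and a cache of $M$ bits. Assume $1\le M\le n\le u,S\le 2^w$ and $w\ge2$. If the
amortized insertion and query times are at most $t_u\ge1$ and $t_q\ge1$, then
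\[
 2^{O(t_q)}\ \ge\ \min\left\{\frac{\lg(n/M)}{\lg(w\,t_u)},\
 \frac{\lg(u/n)}{\lg(w\,t_u\,S/n)}\right\}.
\]
\end{theorem}

\begin{figure}[t]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c}
 & Our lower bound & Deterministic upper bound\\ \hline
$u=n^{1+\eps}$,\ $w=O(\lg n)$,\ $S=n\lg^{O(1)}n$
 & $t_q=\Omega(\lg\lg n)$
 & $O\big(\frac{(\lg\lg n)^2}{\lg\lg\lg n}\big)$ \cite{at}\\
$u=2^w$,\ $w=\lg^{1+\eps}n$,\ $S=n^{O(1)}$
 & $t_q=\Omega(\lg\lg n)$
 & $O\big(\frac{(\lg\lg n)^2}{\lg\lg\lg n}\big)$ \cite{at}\\
either setting, with $t_q=O(1)$
 & $t_u=n^{\Omega(1)}$ & $O(n^{c})$ for any $c>0$ \cite{hmp}
\end{tabular}
\caption{Consequences of Theorem~\ref{thm:main}. The first two lower bounds hold
for any $t_u\le 2^{\lg^{1-\eps}n}$.}\label{fig:bounds}
\end{figure}

Figure~\ref{fig:bounds} lists the main cases. For polylogarithmic words, the
deterministic complexity of the problem in these settings is
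$(\lg\lg n)^{\Theta(1)}$. We do not determine the exponent, which lies between
$1$ and $2$.

Both terms of the minimum are needed. The first is small when fusion trees are
fast, and the second when there is room for a shallow trie. By the theorem,
these are the only ways to reach constant time.

\begin{corollary}\label{cor:const}
Let $n\le u,S\le2^w$. There is a deterministic structure of $O(S)$ words that
supports $n$ insertions and any number of membership queries in constant time
each if and only if $n\le w^{O(1)}$ or $u/n\le(wS/n)^{O(1)}$.
\end{corollary}

For external memory, let a cell be a page of $B\ge\lg n$ words of $O(\lg n)$
bits. Take $u=n^{1+\eps}$ and $M\le n^{1-\eps}$, and allow $nB^{O(1)}$ pages and
update time $B^{O(1)}$. Then $t_q=\Omega(\lg\log_B n)$. For randomized
structures, the query time falls from $\Theta(\log_B n)$ to a constant as the
update time passes $1$~\cite{vz,ip}. For deterministic structures with
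$B=n^{o(1)}$, it stays superconstant.

\paragraph{Techniques.}
Our adversary does not try to identify the hash function in use. It attacks
every query program with a short description at once, and so it also attacks
whichever program the structure ends up using. It eliminates the first probe by
three recursive attacks of decreasing size.

The first attack defeats the programs whose first probes go to few cells. The
second defeats those whose first probes mostly read cells that this attack left
unchanged. The remaining programs probe cells that the insertions paid to write.
We show that the structure is then committed: there is a single distribution of
new keys under which \emph{all} remaining programs often probe one small set of
cells. The third attack uses this distribution.

Epochs of decreasing size come from the chronogram method of Fredman and
Saks~\cite{fs}, which is also used in~\cite{ip}. Removing a probe by adding
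popular cells to the description of the query algorithm follows the cell-probe
elimination of \Patrascu\ and Thorup~\cite{pt06}. Steering insertions into a
bucket is the idea behind the restricted lower bounds above. The main new step
is the commitment lemma (Lemma~\ref{lem:commit}), which finds buckets in an
arbitrary data structure.

\section{Lower Bound}

Section~\ref{sec:prelim} fixes the model and disposes of amortization.
Section~\ref{sec:attack} defines the recursive adversary, which we call an
\emph{attack}. Its base case is in \S\ref{sec:base}, its recursive case in
\S\ref{sec:rec}, and its analysis in \S\ref{sec:analysis}. The commitment lemma
and the probability estimates are proved in \S\ref{sec:prob}.
Section~\ref{sec:together} derives the results of the introduction.

\subsection{Preliminaries: the model and amortization}\label{sec:prelim}

The memory and the cache start with fixed contents, and nothing else is carried
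from one operation to the next. Within an operation, computation and scratch
space are free. The \emph{cost} of an operation is the number of times it reads
or writes a cell. Queries are allowed to write. Give each insertion the
\emph{price} $t_u$ and each query the price $t_q$. The amortized bounds mean
that a sequence of operations from the initial state costs at most its total
price, provided it inserts at most $n$ keys, all distinct.

Round $t_u$ up to an integer, let $t=\lceil 2t_q\rceil\ge2$, and define
\begin{gather*}
J=3^t,\qquad K=6Jt_u,\qquad D=256JKw,\qquad \Gamma_i=D^{2^{i+1}-1},\\
A=D\Gamma_t,\qquad \gamma=A^{-4J},\qquad \Lambda=\gamma^{-3J},\qquad
\Lambda_i=\Lambda^{9^i}.
\end{gather*}
The largest quantity we use is $\Lambda_t$, and
$\lg\Lambda_t=2^{O(t)}\lg(wt_u)$. We will derive a contradiction from
\begin{equation}\label{eq:assume}
 n\ge 2K\Lambda_tM\qquad\text{and}\qquad u\ge n\,(\Lambda_tS/n)^J .
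\end{equation}
Put $p_0=\lfloor n/(2K\Lambda_t)\rfloor$. Then $p_0\ge M$ and
$p_0\ge n/(4K\Lambda_t)$.

\paragraph{Epochs.}
The adversary may \emph{ban} a key, which is a private promise never to insert
it. A key is \emph{fresh} if it has been neither inserted nor banned. An
\emph{epoch} with distribution $\mu$ and size $m$ draws $x_1,\dots,x_m$
independently from $\mu$. For each draw in turn, if the key is fresh, a fair
coin decides whether it is inserted or banned. Hence the membership of a key
never changes after it has been drawn. The epoch ends with some further
operations, its \emph{padding}, which use up the credit the structure has saved.

\begin{lemma}\label{lem:pad}
Consider $J$ epochs whose sizes sum to at most $n/K$. Each padding can be chosen
as a function of the past so that the following holds. An epoch of size $m$,
with its padding, writes at most $Km$ cells and uses up at most $Km$ fresh keys.
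After the last epoch, every possible query costs at most $t$.
\end{lemma}

\begin{proof}
Call a sequence of operations \emph{legal} at a given moment if it inserts only
fresh keys, each at most once, and keeps the total number of insertions at most
$n$. Call the state \emph{$\rho$-calm} if every legal sequence costs at most
$\rho$ times its price. The initial state is $1$-calm, and banning keys
preserves calmness.

Suppose an epoch starts in a $\rho$-calm state with $\rho\le2$. Let $\sigma$ be
its sequence of at most $m$ insertions, and let $\rho'=\rho+1/J$. Every sequence
$\varphi$ that is legal after $\sigma$ satisfies
\[
 \cost(\varphi)-\rho'\price(\varphi)\ \le\
 \rho\price(\sigma)-\price(\varphi)/J .
\]
The left side is zero for the empty sequence and nonnegative for only finitely
many $\varphi$. Take a maximizer as the padding. By maximality, the new state is
$\rho'$-calm. By the inequality, $\price(\varphi)\le2Jt_um$. So the epoch costs
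at most $2(2J+1)t_um\le Km$ and uses up at most $(2J+1)m\le Km$ keys. This leaves
room for the insertions of later epochs. After $J$ epochs the state is $2$-calm,
so a single query costs at most $2t_q\le t$.
\end{proof}

\subsection{Attacks}\label{sec:attack}

\paragraph{Programs.}
An \emph{$i$-probe program} $P$ has a domain $Y_P\subseteq[u]$. For each
$x\in Y_P$ it has a decision tree that makes exactly $i$ reads from memory and
outputs a bit. For $i\ge1$, let $f_P(x)$ be the address of the first read. On a
given memory, $P$ \emph{errs} on a drawn key $x$ if $x\in Y_P$ and the output
differs from the membership of $x$. Draws are counted with multiplicity.

A \emph{patch} of size $q$ gives values for at most $q$ cells. There are at most
$(S2^w+1)^q\le2^{3wq}$ such patches. A read made \emph{through} a patch returns
the patch's value for that cell, if there is one. Patches let a program running
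on the present memory imitate a program running on a later memory.

\paragraph{Interface.}
The procedure $\Attack_i(\calP,p,\mu,\delta)$ receives a class $\calP$ of
$i$-probe programs, an integer $p$, a distribution $\mu$ on $[u]$, and a number
$\delta$. The top call has $i=t$, $p=p_0$, $\delta=1$ and uniform $\mu$.

\begin{invariant}\label{inv}
In every call:
\begin{enumerate}
\item[(a)] $|\calP|\le2^p$, and $\mu(Y_P)\ge\delta$ for all $P\in\calP$;
\item[(b)] $p\ge p_0$, \ $\Lambda_ip\le\Lambda_tp_0$, \ and
  $\delta/\Gamma_i\ge1/\Gamma_t$;
\item[(c)] $\mu(x)\le\gamma/n$ for all $x$.
\end{enumerate}
\end{invariant}

The adversary is randomized and may abort. If it does not, it achieves the
following.

\begin{lemma}\label{lem:attack}
$\Attack_i(\calP,p,\mu,\delta)$ runs $3^i$ epochs. Their sizes lie in
$[\Lambda p,\Lambda_ip]$, and each is at most half of the previous one. On the
memory at the end of the call, every $P\in\calP$ errs on at least a
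$\delta/\Gamma_i$ fraction of the draws of one of these epochs.
\end{lemma}

\paragraph{Random steps and checks.}
Besides its recursive calls, each call performs one \emph{random step}, which
makes $k=\Lambda p$ independent, identically distributed draws. A step comes
with \emph{checks}, which are determined by the history before the step. The
adversary aborts if any check fails.

Most checks concern a function $F$ of the draws that changes by at most $1/k$
when one draw is changed. To \emph{test} $F$ is to check that
$F\le\E F+\gamma$. By the bounded differences inequality~\cite{mcd}, a test
fails with probability at most $e^{-2\gamma^2k}$. Some checks are listed with
the construction, and the others in \S\ref{sec:prob}.

\subsubsection{Base case}\label{sec:base}

$\Attack_0$ runs one epoch with distribution $\mu$ and size $m=\Lambda p$. This
is its random step. For each $P\in\calP$, it checks that $P$ errs on at least
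$\delta m/8$ draws. Since $\Gamma_0\ge8$, this gives Lemma~\ref{lem:attack} for
$i=0$.

The output of a $0$-probe program does not depend on the memory. At most $n$
keys are ever used up. So, given all earlier draws and coins, the next draw is a
fresh key of $Y_P$ with probability at least $\delta-\gamma$, and then its coin
contradicts $P$ with probability $1/2$. Invariant~\ref{inv}(b) gives
$\gamma\le\delta/8$, so each draw is an error with conditional probability at
least $\delta/4$. By the Azuma--Hoeffding inequality, the check for $P$ fails
with probability at most $e^{-2\gamma^2m}$.

\subsubsection{The recursive construction}\label{sec:rec}

For $i\ge1$, let $H=\Lambda_{i-1}$ and define
\[
 p_1=H^8p,\quad p_2=H^5p,\quad p_3=H^3p,\qquad
 \tau=\frac1{\Lambda Hp_2},\qquad
 \alpha=\frac{\delta}{2\Gamma_{i-1}},\qquad
 \beta=\frac{\alpha}{32JK}.
\]
Since $\Gamma_i=D\Gamma_{i-1}^2$, we have
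\begin{equation}\label{eq:beta}
 \frac{\beta}{4\Gamma_{i-1}}\ \ge\ \frac{\delta}{\Gamma_i}\ \ge\ \frac1{\Gamma_t}.
\end{equation}
In particular $\beta/4\ge\gamma\ge1/H$ and $\alpha/(8J)\ge1/A$. There will be
three recursive calls, with parameters $p_1,p_2,p_3$. By Lemma~\ref{lem:pad} and
the decay of epoch sizes, the call with parameter $p_r$ writes at most $2KHp_r$
cells.

A cell $c$ is \emph{heavy} for $P$ if $\mu\{x\in Y_P:f_P(x)=c\}>\tau$. Each
program has at most $1/\tau$ heavy cells. Call $P$ \emph{heavy} if the keys whose
first probe goes to a heavy cell have measure at least $\delta/2$, and
\emph{light} otherwise. Shrink the domain of a heavy program to these keys, and
the domain of a light program to its other keys. From now on $Y_P$ denotes the
shrunken domain. It has measure at least $\delta/2$, and any error on it is an
error of the original program.

\paragraph{The first call.}
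The class $\calP_1$ has one program for each choice of a heavy $P$, of values for
its heavy cells, and of a patch of size $4KHp_2$. This program has domain $Y_P$
and simulates $P$. It answers the first read from the chosen values, and makes
the other $i-1$ reads through the patch. Run
$\Attack_{i-1}(\calP_1,p_1,\mu,\delta/2)$.

\paragraph{The middle call.}
Take a snapshot of the whole memory. The class $\calP_2$ has one program for
each light $P$ and each patch of size $2KHp_3$. This program has domain $Y_P$
and simulates $P$, making all reads through the patch. It directs the first read
to the snapshot, so it reads the memory only $i-1$ times. The snapshot is the
same for all programs and does not enlarge the class. Run
$\Attack_{i-1}(\calP_2,p_2,\mu,\delta/2)$.

Let $W$ be the set of cells written during the middle call. A light program $P$
is a \emph{survivor} if, in some epoch of that call, at least an $\alpha/2$
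fraction of the draws $x$ satisfy $x\in Y_P$ and $f_P(x)\in W$. Let $\bar\mu$ be
the pointwise maximum of the distributions used by the epochs of that call.

\begin{lemma}[Commitment]\label{lem:commit}
Suppose no check has failed by the end of the middle call. Then there is a
finitely supported distribution $\Xi$ on pairs $(\nu,C)$, where $\nu$ is a
distribution on $[u]$ and $C$ is a set of at most $2H$ cells, such that:
\begin{enumerate}
\item[(i)] pointwise, $\nu\le2AS\bar\mu$ always, and $\E_\Xi[\nu]\le A\bar\mu$;
\item[(ii)] every survivor $P$ satisfies
  $\E_\Xi\big[\nu\{x\in Y_P:f_P(x)\in C\}\big]\ge\beta/2$.
\end{enumerate}
\end{lemma}

We call each such $\nu$ a \emph{bucket}. For an ordinary hash table, one can
take $C$ to be a single cell and $\nu$ to be uniform on the keys that hash to it.

\paragraph{Refocusing.}
This is the random step of $\Attack_i$. Draw $k=\Lambda p$ pairs $(\nu_l,C_l)$
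from $\Xi$, and set
\[
 \mu'=\frac1k\sum_{l=1}^k\nu_l,\qquad C'=\bigcup_{l=1}^kC_l .
\]
For each survivor $P$, test the function
$-\frac1k\sum_l\nu_l\{x\in Y_P:f_P(x)\in C_l\}$. When these tests pass, every
survivor has
\begin{equation}\label{eq:hit}
 \mu'\{x\in Y_P:f_P(x)\in C'\}\ \ge\ \beta/2-\gamma\ \ge\ \beta/4 .
\end{equation}
Also check that
\begin{equation}\label{eq:flat}
 \max_x\mu'(x)\ \le\ \frac{2ADS}{k}\,\max_x\bar\mu(x).
\end{equation}

\paragraph{The last call.}
The class $\calP_3$ has one program for each survivor $P$ and each choice of
values for $C'$. Its domain is $\{x\in Y_P:f_P(x)\in C'\}$. It simulates $P$,
answering the first read from the chosen values. Run
$\Attack_{i-1}(\calP_3,p_3,\mu',\beta/4)$.

\subsubsection{Analysis of an attack}\label{sec:analysis}

Here we assume Lemma~\ref{lem:commit} and that no check has failed.

\paragraph{The invariant.}
Since $H\ge\Lambda\ge D$, the three classes satisfy
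\begin{align*}
 \lg|\calP_1|&\le p+w\Lambda Hp_2+12wKHp_2\le H^3p_2=p_1,\\
 \lg|\calP_2|&\le p+6wKHp_3\le H^2p_3=p_2,\\
 \lg|\calP_3|&\le p+2wH\Lambda p\le H^3p=p_3 .
\end{align*}
The domains have the required measure by construction and by~\eqref{eq:hit}.
This proves (a). Part (b) follows from $p\le p_r$, from
$Hp_r\le H^9p=\Lambda_ip$, and from~\eqref{eq:beta}.

For (c), consider the largest probability of any key under any distribution
created so far. It starts at $1/u$. By~\eqref{eq:flat}, a refocusing multiplies
it by at most
\[
 \frac{2ADS}{\Lambda p_0}\ \le\ \frac{8ADK}{\Lambda}\cdot\frac{\Lambda_tS}{n}
 \ \le\ \frac{\Lambda_tS}{n}.
\]
There are fewer than $J$ refocusings in all. By~\eqref{eq:assume}, the largest
probability never exceeds $1/(\Lambda_tS)\le\gamma/n$.

\paragraph{Epoch sizes.}
By induction, the call with parameter $p_r$ has sizes in $[\Lambda p_r,Hp_r]$.
We have $\Lambda p_1\ge2Hp_2$ and $\Lambda p_2\ge2Hp_3$, so the sizes keep
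halving from one call to the next. All sizes are fixed in advance. Over the
whole top call they sum to at most $2\Lambda_tp_0\le n/K$, as
Lemma~\ref{lem:pad} requires.

\paragraph{Errors.}
Fix $P\in\calP$ and run it on the memory at the end of the last call, which we
refer to as the final memory.

\begin{itemize}
\item \emph{$P$ is heavy.} Give its heavy cells their final values, and let the
patch hold the final values of all cells written after the first call. The
resulting member of $\calP_1$, run at the end of the first call, gives the same
outputs as $P$. By induction, $P$ errs on an $\alpha$ fraction of some epoch.

\item \emph{$P$ is light but not a survivor.} Let the patch hold the final values
of all cells written in the last call. The resulting member of $\calP_2$, run at
the end of the middle call, agrees with $P$ on every $x\in Y_P$ with
$f_P(x)\notin W$. By induction it errs on an $\alpha$ fraction of some epoch of
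the middle call. Hence $P$ errs on at least an $\alpha/2$ fraction of that epoch.

\item \emph{$P$ is a survivor.} Give $C'$ its final values. The resulting member
of $\calP_3$ agrees with $P$ on its domain. By induction, $P$ errs on a
$\beta/(4\Gamma_{i-1})$ fraction of some epoch.
\end{itemize}

By~\eqref{eq:beta}, each of these fractions is at least $\delta/\Gamma_i$. This
proves Lemma~\ref{lem:attack}.

\subsubsection{Probabilistic analysis}\label{sec:prob}

We now prove Lemma~\ref{lem:commit}. Under $\mu$, a light program spreads its
first probes over many more cells than the middle call can write. There are two
ways in which a mixture of light programs can still hit $W$ often. Individual
keys may have favorite cells, which are written once those keys are drawn. Or a
refocusing inside the middle call may concentrate the probes. Buckets are drawn
independently, so this happens only when individual buckets have favorite cells.
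Either way we obtain small sets of cells that can serve as the sets $C$.

\paragraph{Overloaded cells.}
For a nonnegative vector $L$ indexed by cells, write $L(C)=\sum_{c\in C}L(c)$.
Define its \emph{excess} over a threshold $y$ by
\[
 \ex_y(L)=\sum_c\big(L(c)-y\big)_+,\qquad\text{where } z_+=\max\{z,0\}.
\]
The excess increases with $L$ and decreases with $y$. It also satisfies
\[
 L(C)\le\ex_y(L)+y|C|,\qquad
 \ex_{y+y'}(L+L')\le\ex_y(L)+\ex_{y'}(L'),\qquad
 \ex_{Ay}(AL)=A\ex_y(L).
\]

\begin{lemma}\label{lem:load}
Let $L_1,\dots,L_k$ be independent nonnegative random vectors. Suppose each has
entries at most $y$ and total at most $1/k$. Let $L=\sum_lL_l$ and $\ell=\E L$.
Then
\[
 \E[\ex_y(L)]\le2\ex_{\gamma y}(\ell)+2\gamma .
\]
Changing one $L_l$ changes $\ex_y(L)$ by at most $1/k$.
\end{lemma}

\begin{proof}
For each cell $c$,
\[
 y\,(L(c)-y)_+\ \le\ L(c)\,(L(c)-y)_+\ \le\ \sum_{l\ne l'}L_l(c)L_{l'}(c).
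\]
So $\E[(L(c)-y)_+]\le\ell(c)^2/y$, which is at most $2\gamma\ell(c)$ when
$\ell(c)\le2\gamma y$. For the other cells,
$\E[(L(c)-y)_+]\le\ell(c)\le2(\ell(c)-\gamma y)$. Now sum over $c$, using
$\sum_c\ell(c)\le1$. For the last claim, note that $\ex_y(L)$ lies between
$\ex_y(L-L_l)$ and $\ex_y(L-L_l)+1/k$.
\end{proof}

\paragraph{Mixtures of programs.}
Fix a call with $i\ge1$, and keep the notation of \S\ref{sec:rec}. For a
distribution $\pi$ on its light programs and a distribution $\nu$ on keys, let
\[
 \pi_x(c)=\Pr_{P\sim\pi}[x\in Y_P\text{ and }f_P(x)=c],\qquad
 \nu\pi(c)=\sum_x\nu(x)\,\pi_x(c).
\]
We define $\nu q$ in the same way for any family of vectors $(q_x)_{x\in[u]}$.
By the definition of light programs, $\mu\pi(c)\le\tau$ for every $c$.

A \emph{sparse mixture} $\lambda$ is the empirical distribution of a sequence of
$H^5$ light programs. There are at most $2^{H^5p}=2^{p_2}$ sparse mixtures, and
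they are all known before the middle call begins. For each bucket $\nu$ drawn by
a refocusing anywhere inside the middle call, let
\[
 C_\lambda(\nu)=\{c:\nu\lambda(c)>1/H\}.
\]
Call a key $x$ \emph{pinned} for $\lambda$ if $\lambda_x(C)\ge\beta$ for some $C$
that is either one of these sets or a single cell.

\begin{lemma}\label{lem:pin}
For each sparse mixture $\lambda$, we can add at most three tests to each random
step inside the middle call so that the following holds when they pass. If an
epoch of the middle call has distribution $\mu^*$ and draws $x_1,\dots,x_m$, then
\[
 \frac1m\sum_{l=1}^m\lambda_{x_l}(W)\ \le\
 \mu^*\{x:x\text{ is pinned for }\lambda\}+\frac{\alpha}{4J}.
\]
\end{lemma}

These tests, for all sparse mixtures of all calls, complete the adversary's list
of checks.

\begin{proof}
Let $\mu_0=\mu$, and let $\mu_1,\mu_2,\dots$ be the distributions created inside
the middle call, in order of creation. There are fewer than $J$ of them. Each
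epoch of the middle call uses $\mu_0$ or one that has already been created. For
$a\ge1$, the distribution $\mu_a$ is the average of $k\ge\Lambda p_2$ independent
buckets. By Lemma~\ref{lem:commit}(i) for the inner call that drew them, which we
may assume by induction on $i$, their mean is at most
$A(\mu_0+\dots+\mu_{a-1})$.

\emph{Refocusings.}
We define vectors $\lambda_x=q^0_x\ge q^1_x\ge\cdots$ by discarding the probes
that go to the favorite cells of a key's own bucket. If
$\mu_a=\frac1k\sum_l\nu_l$, let
\[
 q^a_x(c)=q^{a-1}_x(c)\sum_{l:\ c\notin C_\lambda(\nu_l)}
 \frac{\nu_l(x)}{k\mu_a(x)}
\]
when $\mu_a(x)>0$, and $q^a_x=q^{a-1}_x$ otherwise. The weights
$\nu_l(x)/(k\mu_a(x))$ sum to $1$ over all $l$. Therefore
\begin{equation}\label{eq:trim}
 \sum_c\big(q^{a-1}_x(c)-q^a_x(c)\big)\ \le\
 \max_l\lambda_x\big(C_\lambda(\nu_l)\big).
\end{equation}

Let $y_a=\tau\gamma^{-2a}$ and $e_a=\ex_{y_a}(\mu_aq^a)$, so $e_0=0$. For $a\ge1$
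we have $\mu_aq^a=\sum_lL_l$, where $L_l$ equals $\frac1k\nu_lq^{a-1}$ outside
$C_\lambda(\nu_l)$ and is zero on it. Given the history, the $L_l$ are
independent. Their totals are at most $1/k$, and their entries are at most
$1/(Hk)\le\tau\le y_a$. The mean $\ell$ of their sum satisfies
\[
 \ell\ \le\ A\sum_{b<a}\mu_bq^{a-1}\ \le\ A\sum_{b<a}\mu_bq^{b}.
\]
Also $A\sum_{b<a}y_b\le2A\gamma^2y_a\le\gamma y_a$. Hence
$\ex_{\gamma y_a}(\ell)\le A\sum_{b<a}e_b$. At this step we test the function
$e_a$. By Lemma~\ref{lem:load}, passing the test gives
$e_a\le2A\sum_{b<a}e_b+3\gamma$. By induction on $a$,
\begin{equation}\label{eq:excess}
 e_0+\dots+e_a\ \le\ 3\gamma(2A+2)^a\ \le\ 3A^{-2J}.
\end{equation}

\emph{Epochs.}
Consider an epoch with distribution $\mu^*=\mu_a$ and size $m\le Hp_2$. Let $Z$
be the set of keys pinned by a single cell or by a set from one of the first $a$
refocusings. This set is known before the epoch. For $x\notin Z$, all entries of
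$q^a_x$ are below $\beta$, and~\eqref{eq:trim} gives
$\lambda_x(W)\le q^a_x(W)+J\beta$. Put
\[
 L=\frac1m\sum_{l:\ x_l\notin Z}q^a_{x_l},\qquad\text{so that}\qquad
 \E L\le\mu_aq^a .
\]
Write $W=W^-\cup W^+$. Here $W^-$ holds the cells that the middle call wrote
before this epoch, and $W^+$ holds those it writes during or after it. Then
$|W^-|\le2KHp_2$ and $|W^+|\le2Km$. We test three functions of the draws.

\begin{enumerate}
\item The fraction of draws that lie in $Z$. When the test passes, this fraction
is at most $\mu_a(Z)+\gamma$.

\item $L(W^-)$. The set $W^-$ is known before the epoch, and
$y_a|W^-|\le2K\gamma^{-2J}/\Lambda\le\gamma$. So the mean is at most
$e_a+\gamma$. When the test passes, $L(W^-)\le e_a+2\gamma$.

\item $\ex_y(L)$ for $y=\beta/m$. We have
$\gamma y\ge\gamma^2/(Hp_2)=\gamma^2\Lambda\tau\ge y_a$. By
Lemma~\ref{lem:load}, the mean is at most $2e_a+2\gamma$. When the test passes,
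$L(W^+)\le2e_a+3\gamma+2K\beta$, however $W^+$ depends on the draws.
\end{enumerate}
Adding these bounds gives
\[
 \frac1m\sum_l\lambda_{x_l}(W)\ \le\ \mu_a(Z)+(J+2K)\beta+3e_a+6\gamma .
\]
Here $(J+2K)\beta\le4K\beta=\alpha/(8J)$. By~\eqref{eq:excess},
$3e_a+6\gamma\le1/A\le\alpha/(8J)$. Every key of $Z$ is pinned, so the lemma
follows.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:commit}.}
If there are no survivors, take $(\nu,C)=(\mu,\emptyset)$. This satisfies (i)
because the first epoch of the middle call uses $\mu$. Otherwise, let $\pi$ be
any distribution on the survivors. We first construct a distribution $\Xi_\pi$
that satisfies (i), and satisfies (ii) on average over $P\sim\pi$.

At most $JHp_2\le n\le S$ buckets are drawn inside the middle call. For each such
bucket $\nu$, let $C(\nu)=\{c:\nu\pi(c)>1/(2H)\}$. This set has at most $2H$
cells. Let $\calC$ consist of these sets and all single cells, so
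$|\calC|\le2S$.

Draw $H^5$ programs independently from $\pi$, and let $\lambda$ be their sparse
mixture. Consider the numbers $\nu\lambda(c)$, for all these buckets and all
cells, and the numbers $\lambda_x(C)$, for all $x\in[u]$ and $C\in\calC$. There
are at most $3\cdot2^{2w}$ of them. By Hoeffding's inequality, each differs from
its counterpart for $\pi$ by more than $1/(2H)$ with probability at most
$2e^{-H^3/2}$. So we can fix a $\lambda$, made of survivors, for which all the
differences are at most $1/(2H)$. Then $C_\lambda(\nu)\subseteq C(\nu)$ for every
bucket. Thus every key $x$ pinned for $\lambda$ has a set $C\in\calC$ with
\begin{equation}\label{eq:pinned}
 \pi_x(C)\ \ge\ \beta-\frac1{2H}\ \ge\ \frac\beta2 .
\end{equation}

By the definition of a survivor, the quantities
$\frac1m\sum_l\lambda_{x_l}(W)$ sum to at least $\alpha/2$ over the epochs of the
middle call. So one of them is at least $\alpha/(2J)$. Let $\mu^*$ be the
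distribution of that epoch. The tests of Lemma~\ref{lem:pin} passed for every
sparse mixture, including $\lambda$. Hence the pinned keys have $\mu^*$-measure
at least $\alpha/(4J)\ge2/A$.

Assign each pinned key to a set $C\in\calC$ satisfying~\eqref{eq:pinned}. This
splits the pinned keys into at most $2S$ parts. Discard the parts of measure less
than $1/(2AS)$. The remaining parts have total measure at least $1/A$. Let
$\Xi_\pi$ choose one of them with probability proportional to its measure, and
output $\mu^*$ conditioned on that part, together with the part's set $C$. Then
$\nu\le2AS\mu^*$ and $\E[\nu]\le A\mu^*$, so (i) holds.
By~\eqref{eq:pinned}, $\E[\nu\pi(C)]\ge\beta/2$.

As $\pi$ varies, only finitely many distributions $\Xi_\pi$ arise, since each is
determined by an epoch and an assignment of keys to sets of cells. Consider the
finite zero-sum game in which one player picks such a distribution, the other
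picks a survivor, and the payoff is the expectation in (ii). We have shown that
every mixed strategy of the second player has a response with payoff at least
$\beta/2$. By the minimax theorem, some mixture $\Xi$ of the $\Xi_\pi$ has payoff
at least $\beta/2$ against every survivor. Condition (i) is preserved under
mixtures. \qed

\paragraph{The probability of aborting.}
Consider the random step of a call with parameter $p$, given that nothing has
failed so far. Apart from~\eqref{eq:flat}, it has at most $2^p$ checks of its
own. It also lies inside at most $t$ middle calls. A middle call with parameter
$p_2$ adds at most $3\cdot2^{p_2}$ tests, and $p_2\le p$ because parameters grow
down the recursion. Since $\gamma^2\Lambda\ge D$, the probability that any of
these checks fails is at most
\[
 (3t+1)\,2^p\,e^{-2\gamma^2\Lambda p}\ \le\ 2^{-D}.
\]

For~\eqref{eq:flat}, let $z=(2AS/k)\max_x\bar\mu(x)$. By
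Lemma~\ref{lem:commit}(i), each $\mu'(x)$ is a sum of independent terms in
$[0,z]$. Its mean is at most $z$, because $k\le n\le S$. By the Chernoff bound,
it exceeds $Dz$ with probability at most $2^{-D}$. So~\eqref{eq:flat} fails with
probability at most $2^{w-D}$.

There are fewer than $2J$ random steps. The adversary therefore aborts with
probability at most $2J(2^{-D}+2^{w-D})<1$.

\subsection{Putting Everything Together}\label{sec:together}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Assume~\eqref{eq:assume}. For each of the $2^M$ cache states, form a $t$-probe
program with domain $[u]$ by simulating the query algorithm from that state. The
program remembers any writes of the query instead of performing them. It outputs
an arbitrary bit if the query needs more than $t$ reads, and adds dummy reads if
the query needs fewer. Let $\calP$ be this class and let $\mu$ be uniform. Since
$M\le p_0$, the call $\Attack_t(\calP,p_0,\mu,1)$ satisfies Invariant~\ref{inv}.

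Fix a run that does not abort. By Lemma~\ref{lem:pad}, every query in the final
state costs at most $t$. So the program for the final cache state is correct on
every key. By Lemma~\ref{lem:attack}, it errs on some key. This is a
contradiction, and so one of the inequalities in~\eqref{eq:assume} fails. Since
$\lg\Lambda_t=2^{O(t)}\lg(wt_u)$, $J=3^t$ and $t\le3t_q$, we conclude that
\[
 \lg(n/M)\le2^{O(t_q)}\lg(wt_u)\qquad\text{or}\qquad
 \lg(u/n)\le2^{O(t_q)}\lg(wt_uS/n). \tag*{\qed}
\]

\paragraph{Proof of Corollary~\ref{cor:const}.}
Necessity is Theorem~\ref{thm:main} with $M=1$ and $t_u,t_q=O(1)$, after adding
$O(1)$ bits to $w$ if this is needed to address $O(S)$ cells.

For sufficiency, dynamic fusion trees~\cite{pt14} store $N$ keys
deterministically in linear space, with time $O(1+\lg N/\lg w)$ per operation.
This covers the case $n\le w^{O(1)}$. In the other case, cut the universe into
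$n$ intervals of length at most $\lceil u/n\rceil$, indexed by an array. If
$S/n\le w$, each interval has length $w^{O(1)}$, and we keep a fusion tree for
it. If $S/n>w$, each interval has length $(S/n)^{O(1)}$, and we keep a trie of
degree $\lceil S/n\rceil$ and constant depth for it. An insertion allocates
$O(1)$ trie nodes from memory that is initially zero, so the space is $O(S)$.
\qed

\end{document}
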